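# Giant Concentration Fluctuations of the Hard-Sphere Gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider 3D hard spheres in a periodic box, in mechanical equilibrium, and colour them according to a non-constant profile. We study the fluctuations of the colour on the diffusive time scale, as the number of particles $N\to\infty$ and the Knudsen number $\varepsilon\to0$ with $\varepsilon\ge(\log N)^{-1/5}$. We prove that they are $\varepsilon^{-1}$ times larger than in equilibrium. After normalization they converge to the Gaussian field created when the thermal Stokes velocity advects the mean profile, and the structure factor obeys the $|k|^{-4}$ law seen in free diffusion experiments.

To our knowledge, giant nonequilibrium fluctuations have not been derived from Newton's laws before.

The main obstacle is that the coloured gas is far from equilibrium, so the invariant measure gives no variance bound. We obtain one by following the effect of inserting particles, using (1) a screening lemma, (2) a second moment bound on influences, and (3) a non-return estimate for colliding pairs.

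# 1. Introduction

## 1.1 Problem Presentation

We consider spheres of diameter $a$ in $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. A configuration $\omega$ is a finite set of states $z=(x,v)$ whose positions are at least $a$ apart. Particles move freely between collisions. When $z=(x,v)$ and $z_*=(x+an,v_*)$ collide, where $n\in\mathbb S^2$, their velocities become
$$v'=v-((v-v_*)\cdot n)n,\qquad v_*'=v_*+((v-v_*)\cdot n)n .$$

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $dM=M(v)\,dx\,dv$. The initial configuration has the Gibbs law $\mathbb P$, which is the Poisson process of intensity $N\,dM$ conditioned on the exclusion. The flow is defined almost surely and preserves $\mathbb P$ (see [1, 9]). The Knudsen number is $\varepsilon=(Na^2)^{-1}$, and we always assume
$$(\log N)^{-1/5}\le\varepsilon\le1. \tag{1.1}$$

Fix $c_0\in C^\infty(\mathbb T^3;[0,1])$. Given the initial configuration, the particles receive independent colours $\sigma_i\in\{0,1\}$ with means $c_0(x_i(0))$. Colours never change and do not affect the motion. For smooth $\varphi$ and smooth divergence-free $w$, define
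$$u^N_t(w)=\frac1{\sqrt N}\sum_i w(x_i(t/\varepsilon))\cdot v_i(t/\varepsilon),$$
$$\xi^N_t(\varphi)=\frac{\varepsilon}{\sqrt N}\Big(\sum_i\sigma_i\varphi(x_i(t/\varepsilon))-\mathbb E\sum_i\sigma_i\varphi(x_i(t/\varepsilon))\Big).$$
Because of the extra factor $\varepsilon$, the field $\xi^N$ tends to zero when $c_0$ is constant. Our goal is its limit for general $c_0$.

## 1.2 Collision Operators

Write $[h]=h(x,v')-h(x,v)$ and $[h]_*=h(x,v_*')-h(x,v_*)$. A star on a function means evaluation at $v_*$. Put
$$d\varpi=((v-v_*)\cdot n)_+M(v_*)\,dv_*\,dn,\qquad d\gamma=d\varpi\,dM,\qquad \nu(v)=\int d\varpi\simeq\langle v\rangle,$$
$$\mathcal Kh=\int[h]\,d\varpi,\qquad \mathcal Lh=\int([h]+[h]_*)\,d\varpi,\qquad \mathcal R[f,h]=\int f_*[h]_*\,d\varpi .$$
With $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ taken in $L^2(dM)$, we have
$$\int[h]^2d\gamma=-2\langle h,\mathcal Kh\rangle,\qquad \int([h]+[h]_*)^2d\gamma=-4\langle h,\mathcal Lh\rangle,\qquad \|\nu^{-1/2}\mathcal R[f,h]\|^2\le\int f^2[h]^2d\gamma. \tag{1.2}$$

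The null space of $\mathcal K$ is spanned by $1$, and that of $\mathcal L$ by $1,v,|v|^2$. If $\mathcal A$ is either operator and $\mathbf P$ is the projection onto its null space, it is classical (see [9]) that
$$-\langle h,\mathcal Ah\rangle\simeq\|\nu^{1/2}(h-\mathbf Ph)\|^2. \tag{1.3}$$
Let $A=v\otimes v-\frac13|v|^2I$. Let $\hat v$ and $\hat A$ solve $-\mathcal K\hat v=v$ and $-\mathcal L\hat A=A$, orthogonally to the null spaces. The self-diffusion coefficient and the viscosity are
$$D=\frac13\int v\cdot\hat v\,M\,dv,\qquad \eta=\frac1{10}\int A:\hat A\,M\,dv .$$

## 1.3 Main Theorem

Let $\Pi$ be the Leray projection and $c(t)=e^{Dt\Delta}c_0$. The limit system is
$$\begin{cases}\partial_tu=\eta\Delta u+\sqrt{2\eta}\,\Pi\nabla\cdot\dot{\mathbb W},\\ \partial_t\xi=D\Delta\xi-u\cdot\nabla c,\qquad \xi_0=0,\end{cases} \tag{1.4}$$
where $\dot{\mathbb W}$ is a matrix of space-time white noises and $u$ is stationary. Precisely, $u$ is the centred Gaussian process with
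$$\mathbb E\,u_t(w)u_{t'}(w')=\int w\cdot e^{\eta|t-t'|\Delta}\Pi w'\,dx,$$
and
$$\xi_t(\varphi)=-\int_0^tu_r\big((e^{D(t-r)\Delta}\varphi)\nabla c(r)\big)\,dr .$$

**Theorem 1.1.** *Let $N\to\infty$ and $\varepsilon\to0$ under (1.1). Then the finite-dimensional distributions and the covariances of $(u^N,\xi^N)$ converge to those of $(u,\xi)$.*

For $k\in2\pi\mathbb Z^3$, let $\Pi_k$ be the orthogonal projection onto $k^\perp$, with $\Pi_0=I$.

**Corollary 1.2.** *For $t>0$ the structure factor*
$$\mathcal S(t,k)=\lim\frac{\varepsilon^2}{N}\operatorname{Var}\sum_i\sigma_ie^{-\mathrm ik\cdot x_i(t/\varepsilon)}$$
*exists, and as $|k|\to\infty$,*
$$\mathcal S(t,k)=\frac{1}{D(D+\eta)|k|^4}\Big(\int_{\mathbb T^3}|\Pi_k\nabla c(t,x)|^2dx+o(1)\Big).$$

**Remark 1.3.** The field $\xi_t$ is nonzero for every non-constant $c_0$ and every $t>0$. Thus colour observables have variance of order $N\varepsilon^{-2}$, compared with $N$ in equilibrium.

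**Remark 1.4.** The kinetic step, Theorem 2.1, also holds for fixed $\varepsilon$. It is a central limit theorem on arbitrary time intervals, with an explicit variance and a polynomial rate.

**Remark 1.5.** We treat free diffusion at low density. We do not prove tightness in time, and we do not consider boundary-driven steady states.

## 1.4 History and Motivation

Kirkpatrick, Cohen and Dorfman [16] predicted that a fluid carrying a gradient has long-range correlations, with a structure factor proportional to $|k|^{-4}$. Law and Nieuwoudt [20] extended the prediction to mixtures. Vailati and Giglio [26] observed the effect in free diffusion and called it giant fluctuations. The standard theory takes (1.4) as its starting point (see [13]), and it agrees with particle simulations [12]. Rigorous results on nonequilibrium long-range correlations at the hydrodynamic scale, beginning with [24], have concerned stochastic dynamics.

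For hard spheres, Lanford [18] derived the Boltzmann equation for short times, and Deng, Hani and Ma [11] extended the derivation to long times. The mean colour profile is known to follow the linear Boltzmann equation [2] and then the heat equation [3]. These results are laws of large numbers. The closest results on fluctuations are the following.

- Out of equilibrium, the fluctuating Boltzmann equation was derived for short times in [23, 4]. The preprint [21] proves a central limit theorem for one species on each fixed regular kinetic time interval. Neither reaches the hydrodynamic scale.
- In equilibrium, Bodineau, Gallagher, Saint-Raymond and Simonella [5, 6] reached long times. In [7] they derived the fluctuating Stokes–Fourier equations, including the first line of (1.4), for $\varepsilon^{-1}\le\log\log\log N$.
- Fougères [14] treated the fluctuations of a vanishing fraction of tagged particles for short times. In that regime the limiting equal-time covariance is local.

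Giant fluctuations require a finite coloured fraction, a gradient of order one and a diverging number of collisions, all at once.

## 1.5 Difficulties and Methodology

There are three difficulties.

- **A priori bounds.** In [5, 6] the error terms are functions of the configuration at one time, and the Gibbs law controls their variance. Here every error term is multiplied by a colour, which depends on the entire past.
- **Precision.** A set of exceptional particles may be a small fraction of the gas and still contain far more than $\sqrt N$ particles. We must show that its fluctuations are small.
- **Recollisions.** Colliding pairs form a null set, so estimates for typical pairs do not apply to them.

We compare the flows of configurations that differ by one or two particles. A screening lemma shows that, outside a very unlikely set, the flow is Lipschitz for the Hamming distance with constant $N^{o(1)}$. An induction on the four configurations $\omega$, $\omega+z$, $\omega+y$, $\omega+z+y$ then shows that perturbations do not concentrate on a rare set of particles. This resolves the first two difficulties. A Gronwall argument on the first collision resolves the third.

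Several ingredients come from earlier work. The screening lemma builds on the dynamical clusters of Sinai [22], their measure estimates in [8], and the tree summation of [17]. The covariance inequality uses the birth-and-death coupling from Stein's method [25]. First and second differences are standard tools in normal approximation [10, 19]. The use of dual test functions follows the martingale method of [15], and the last step is a Hilbert expansion.

## 1.6 Notation and Convention

Fix $T>0$. The microscopic time is $s=t/\varepsilon\in[0,S]$, where $S=T/\varepsilon$. With an absolute constant $c_*>0$ chosen in Lemma 3.2, set
$$\tau=c_*\varepsilon,\quad K=\lceil S/\tau\rceil,\quad L=(\log N)^2,\quad m=(2L)^K,\quad \delta=N^{-1/20}.$$
By (1.1), $K\lesssim(\log N)^{2/5}$ and $m^K=N^{o(1)}$. Also $a$ and $Na^3$ are $N^{-1/2+o(1)}$.

The symbol $\lesssim$ hides a constant, and $\lessapprox$ hides a factor $N^{o(1)}$. Both may depend on $T$, $c_0$ and the test functions. A quantity is *negligible* if it is $O(N^{-j})$ for every $j$. The absolute constant $\kappa>0$ may decrease from line to line. We write $+$ for disjoint union and put $\mathcal E(Z)=\sum_{(x,v)\in Z}(1+|v|^2)$.

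Section 2 proves the main theorem using Theorem 2.3, which is proved in Section 3.

# 2. Colour Fluctuations

## 2.1 Dual Equations

Fix times $0\le t_1<\dots<t_J\le T$ and real test functions $\varphi_j,w_j$. Put $s_j=t_j/\varepsilon$, $B_i=c_0(x_i(0))$ and
$$X=\sum_j\sum_i\Big(\varepsilon B_i\varphi_j(x_i(s_j))+w_j(x_i(s_j))\cdot v_i(s_j)\Big).$$

A dot denotes $\partial_s+v\cdot\nabla_x$. For $h\in\{1,c_0,c_0^2\}$, let $f^h$ solve $\dot f^h=\varepsilon^{-1}\mathcal Kf^h$ with $f^h(0)=h$. Write $f=f^{c_0}$ and $\tilde f=f^{c_0^2}$. Let $\phi,g$ vanish for $s>s_J$ and solve, backward in time,
$$\dot\phi+\varepsilon^{-1}\mathcal K\phi=0,\qquad \dot g+\varepsilon^{-1}\mathcal Lg+\varepsilon^{-1}\mathcal R[f,\phi]=0, \tag{2.1}$$
with jumps $\phi(s_j-)-\phi(s_j+)=\varepsilon\varphi_j$ and $g(s_j-)-g(s_j+)=w_j\cdot v$. Values at time $0$ are left limits.

The maximum principle gives $0\le f^h\le1$ and $|\nabla_xf^h|+|\phi|+|\nabla_x\phi|\lesssim1$. Energy conservation gives
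$$\int\big(\langle v'\rangle^2+\langle v_*'\rangle^2+\langle v_*\rangle^2\big)d\varpi\le(\nu+C)\langle v\rangle^2 .$$
Hence Duhamel's formula yields
$$|g|+|\nabla_xg|\lesssim e^{CS/\varepsilon}\langle v\rangle^2\lessapprox\langle v\rangle^2. \tag{2.2}$$

Define $\Sigma=\|c_0\phi(0)+g(0)\|^2+\int_0^SQ\,ds$, where
$$Q=\frac1{2\varepsilon}\int\Big\{\big(f[\phi]+f_*[\phi]_*+[g]+[g]_*\big)^2+2(\tilde f-f^2)[\phi]^2\Big\}d\gamma. \tag{2.3}$$
Jensen's inequality gives $\tilde f\ge f^2$, so $Q\ge0$.

**Theorem 2.1.** *Under (1.1), uniformly for $|r|\le1$,*
$$\Big|\mathbb Ee^{\mathrm ir(X-\mathbb EX)/\sqrt N}-e^{-r^2\Sigma/2}\Big|+\Big|\frac{\operatorname{Var}X}{N}-\Sigma\Big|\lesssim N^{-\kappa}.$$

## 2.2 Preliminaries

Let $\chi(z,\omega)$ be the indicator that $\omega+z$ satisfies the exclusion. In that case we call $z$ *admissible*. The definition of $\mathbb P$ gives the Georgii–Nguyen–Zessin formula
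$$\mathbb E\sum_{z\in\omega}\Psi(z,\omega-z)=N\int\mathbb E[\chi(z,\omega)\Psi(z,\omega)]\,dM. \tag{2.4}$$
In particular, all correlation functions are bounded by those of the Poisson process.

The invariance of $\mathbb P$ and (2.4) give the usual flux formula
$$\mathbb E\sum_{\text{collisions}}\Psi(s,z,z_*,\text{rest})=\frac N\varepsilon\iint\mathbb E[\chi(z,\omega)\chi(z_*,\omega)\Psi(s,z,z_*,\omega)]\,d\gamma\,ds. \tag{2.5}$$
Here the sum is over ordered incoming pairs, and $z_*=(x+an,v_*)$. Likewise, the particles $z_*$ that hit a given free trajectory $z(s)$, together with the remaining configuration, have intensity
$$\varepsilon^{-1}\chi(z_*,\omega)\,ds\,d\varpi\,\mathbb P(d\omega). \tag{2.6}$$

**Infection.** Run two configurations $\zeta+U$ and $\zeta+V$ in the same time direction. The particles of $U$ and $V$ are *infected* from the start. A particle of $\zeta$ becomes infected, permanently and in both systems, when it collides with an infected particle in either system. Until then it has the same trajectory in both.

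The *trace* at a given time is the set of positions, in both systems, of the particles infected so far. When $V=\emptyset$ we speak of the infection by $U$ over $\zeta$. We say that $U$ and $U'$ *meet over* $\zeta$ if their traces are within distance $a$ at some time other than the starting time.

**Lemma 2.2 (superposition).**

*(a) The infected set and the trace of $(\zeta+U,\zeta+V)$ are contained in the unions of those of $U$ and of $V$ over $\zeta$.*

*(b) As long as $U$ and $U'$ have not met over $\zeta$, they infect disjoint sets. In $\zeta+U+U'$, a particle moves as in $\zeta+U$ if it is infected by $U$, and as in $\zeta+U'$ otherwise. The infected set and the trace of $U$ are the same over $\zeta+U'$ as over $\zeta$. The trace of $U+U'$ is the union of the two traces.*

*Proof.* (a) Consider a collision in $\zeta+U$. If one of the two particles is infected by $U$, then both are. Otherwise the collision also occurs in $\zeta$, so if one is infected by $V$, then both are. The same holds for collisions in $\zeta+V$. Thus the infection never leaves the union. A particle not infected by $U$ has the same position in $\zeta+U$ as in $\zeta$, which gives the claim on traces.

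(b) Along the trajectories described, a particle infected by $U$ never touches one infected by $U'$. Each contact is therefore a collision of $\zeta+U$ or of $\zeta+U'$, and these trajectories solve the equations of motion. All claims follow by induction over the collision times. ∎

Let $q^\pm(z,y)$ be the probability that $z$ and $y$ are each admissible for $\omega$ and meet over $\omega$ within time $S$, forward ($+$) or backward ($-$).

**Moves.** A *move* $p$ of $\omega$ deletes a particle or inserts an admissible one, and produces $\omega^p$. Let $\Lambda_\omega$ be the counting measure on deletions plus the measure $N\chi\,dM$ on insertions. By (2.4), the measure $\mathbb P(d\omega)\Lambda_\omega(dp)$ is unchanged when a move is exchanged with its reverse. The *influence* on a particle $i\in\omega$ is
$$d_i(\omega)=\Lambda_\omega\{p:\ i\text{ is infected in }(\omega,\omega^p)\text{ within time }S,\text{ forward or backward}\}.$$

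**Theorem 2.3 (insertion estimates).** *There is a set $\mathcal G$ of configurations, with $\mathbb P(\mathcal G^c)$ negligible, such that the following hold for time $S$ in each direction.*

*(i) For $\omega_1,\omega_2\in\mathcal G$, at most $m|\omega_1\triangle\omega_2|$ particles are infected. Starting from $\omega\in\mathcal G$, all speeds are at most $L$, and each particle has at most $m$ distinct collision partners.*

*(ii) $\iint q^\pm\,dM\,dM\lessapprox N^{-1}$ and $\mathbb E\sum_id_i^2\lessapprox N$.*

*(iii) $\int q^-(z,z_*)\,d\gamma\lessapprox N^{-1/6}$.*

All functionals below are bounded by $N^C(1+\mathcal E(\omega))^C$, so events of negligible probability contribute negligibly. Covariances of complex variables are taken without conjugation.

**Lemma 2.4 (covariance estimate).** *Suppose $|F(\omega_1)-F(\omega_2)|\le\ell|\omega_1\triangle\omega_2|$ on $\mathcal G$, with $\ell\le N$. Up to negligible terms,*
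$$|\operatorname{Cov}(F,G)|\lesssim\ell\,\mathbb E\int|G(\omega^p)-G(\omega)|\,\Lambda_\omega(dp),\qquad \|F-\mathbb EF\|_{L^4(\mathbb P)}\lesssim\ell\sqrt N. \tag{2.7}$$
*In particular, if $|G|\lesssim1$, then up to a negligible term*
$$|\operatorname{Cov}(F,G)|\lesssim\ell\,\mathbb E\Big[\mathbf 1_{G\ne0}\,\Lambda_\omega\{p:G(\omega^p)\ne G(\omega)\}\Big]. \tag{2.8}$$

*Proof.* We may take $F$ real. Replacing it by $\inf_{\zeta\in\mathcal G}(F(\zeta)+\ell|\omega\triangle\zeta|)$, we may also take it Lipschitz everywhere.

Let $P_r$ be the reversible Markov semigroup with jump rates $\Lambda_\omega$. Couple two copies by proposing the same insertions and deleting common particles together. Each discrepancy disappears at rate one. It creates a new one at rate at most $\frac43\pi Na^3\le\frac12$. Hence $P_rF$ has Lipschitz constant at most $e^{-r/2}\ell$. The first bound now follows from
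$$\operatorname{Cov}(F,G)=\frac12\int_0^\infty\mathbb E\int\big(P_rF(\omega^p)-P_rF(\omega)\big)\big(G(\omega^p)-G(\omega)\big)\Lambda_\omega(dp)\,dr .$$
For centred $F$, taking $G=F^3$ gives $\mathbb EF^4\lesssim\ell^2\,\mathbb E[F^2(N+|\omega|)]$, which implies the second bound. Finally, if a move changes $G$, then $G$ is nonzero before or after it. Reversing the move in the second case gives (2.8). ∎

Since $\mathbb P$ is invariant, these results apply to a functional of the trajectories viewed as a function of the configuration at any fixed time in $[0,S]$.

## 2.3 Remainder Estimates

Put $\psi_i(s)=B_i\phi(s,z_i(s))+g(s,z_i(s))$, and let $\Delta$ be the jump of $\sum_i\psi_i$ at a collision. The jump conditions in (2.1) give
$$X=\sum_i\psi_i(0)+\int_0^S\sum_i\dot\psi_i\,ds+\sum_{\text{collisions}}\Delta .$$

We first remove some exceptional collisions. A particle is *calm* at time $s$ if $s\ge\delta$, it has no collision in $[s-\delta,s)$, and it has at most $m$ collisions in $[0,s)$. A collision is *regular* if both particles are calm. Let $\mathcal I$ be the set of particles that have an irregular collision in $[0,S]$, and define
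$$\tilde X_s=\sum_i\psi_i(0)+\int_0^s\sum_i\dot\psi_i\,ds'+\sum_{\text{regular collisions before }s}\Delta .$$
Each particle has at most $m+1$ regular collisions. By Theorem 2.3(i) and (2.2), $X$ and $\tilde X_s$ are Lipschitz on $\mathcal G$ with constant $N^{o(1)}$, as functions of the configuration at any fixed time.

When $\omega+z$ is the configuration at time $s$, let $\theta(z,\omega)$ be the indicator that $z$ is calm. Let $B^h(z,\omega)$ be the value of $h$ at the initial position of $z$. Both are set to zero if the exclusion fails, and both depend on $s$.

**Lemma 2.5 (irregular collisions).** *For $s\ge\delta$ we have $\int\mathbb P(\theta(z,\omega)=0)\,dM\lessapprox\delta$. With influences computed at any fixed time,*
$$\mathbb E\sum_{i\in\mathcal I}d_i\lessapprox N\sqrt\delta. \tag{2.9}$$
*Moreover $\operatorname{Var}(X-\tilde X_S)\lessapprox N\sqrt\delta$.*

*Proof.* **Step 1: Probabilities.** By (2.4) and (2.6), the probability that $z$ is inadmissible or has a collision in $[s-\delta,s)$ is $\lessapprox\delta\langle v\rangle$.

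On $\mathcal G$, a particle with more than $m$ collisions hits some partner twice. By Lemma 2.2(b), at the second of these collisions the pair meets backward over the rest. By (2.5) and Theorem 2.3(iii), the expected number of such collisions is $\lessapprox N^{5/6}$. With (2.4), this proves the first claim.

A collision after time $\delta$ is irregular only if the pair meets backward or $\theta(z,\omega)\theta(z_*,\omega)=0$. Hence (2.5) gives $\mathbb E|\mathcal I|\lessapprox N\delta$. The Cauchy–Schwarz inequality and Theorem 2.3(ii) give (2.9).

**Step 2: Variance.** Write $X-\tilde X_S=\sum_{i\in\mathcal I}H_i$, where $H_i$ is the sum of the jumps of $\psi_i$ at irregular collisions. Since $H_i$ is the difference of the contributions of $i$ to $X$ and to $\tilde X_S$, we have $|H_i|\lessapprox1$ on $\mathcal G$.

Make a move at time $0$. If $i$ is not infected, none of its partners was infected when it collided with $i$, so $H_i$ is unchanged. By (2.7) and the reversal of moves, the variance is $\lessapprox\mathbb E\sum_{i\in\mathcal I}d_i$, up to a negligible term. ∎

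**Lemma 2.6 (mean colour).** *For $0\le s\le S$, $\int|\mathbb EB^h(z,\omega)-f^h(s,z)|\,dM\lessapprox N^{-1/6}$.*

*Proof.* Let $\vartheta$ solve $\dot\vartheta+\varepsilon^{-1}\mathcal K\vartheta=0$ on $[0,s]$, with continuous final datum bounded by one. By (2.4) and (2.5),
$$\frac d{ds}\langle\mathbb EB^h,\vartheta\rangle=\langle\mathbb EB^h,\dot\vartheta\rangle+\frac1\varepsilon\int\mathbb EB^h(z,\omega+z_*)\,[\vartheta]\,d\gamma .$$
Replacing $B^h(z,\omega+z_*)$ by $B^h(z,\omega)$ changes the expectation by at most $q^-(z,z_*)+CNa^3$. After this replacement the two terms cancel. At time zero, $\mathbb EB^h=h+O(Na^3)$. We conclude by Theorem 2.3(iii) and duality. ∎

**Lemma 2.7 (decorrelation).** *There is $\varrho(s,x)\in[0,1]$ with $\iint\varrho\,dx\,ds\lesssim N^{-\kappa}$ such that, for every $G\in L^2(\mathbb P)$,*
$$\int\big|\operatorname{Cov}\big(B^h((x,v),\omega),G\big)\big|\,M(v)\,dv\le\varrho(s,x)\,\|G\|_{L^2(\mathbb P)}.$$

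*Proof.* Let $\beta=B^h-\mathbb EB^h$ and $R_s(z,y)=\mathbb E\,\beta(z,\omega)\beta(y,\omega)$. For any probability measure $\lambda$, inserting phases and using Cauchy–Schwarz in $L^2(\mathbb P)$ gives
$$\int|\mathbb E\,\beta(z,\omega)G|\,\lambda(dz)\le\|G\|_{L^2(\mathbb P)}\Big(\iint|R_s|\,d\lambda\,d\lambda\Big)^{1/2}. \tag{2.10}$$
So we may take $\varrho(s,x)^2=\iint|R_s((x,v),(x,w))|M(v)M(w)\,dv\,dw$.

**Step 1: Independent positions.** Let $e_y(z)$ be the sign of $R_s(z,y)$. By (2.4),
$$\int|R_s(z,y)|\,dM(z)=\frac1N\,\mathbb E\sum_{z\in\omega}e_y(z)B^h(z,\omega-z)\,\beta(y,\omega-z).$$
We have $\beta(y,\omega-z)=\beta(y,\omega)$ unless $y$ and $z$ meet backward. After integration in $y$, this replacement costs at most $\iint q^-\,dM\,dM$. What remains is the covariance of a bounded variable with a functional whose Lipschitz constant is $\lessapprox N^{-1}$. The moment bound in (2.7) gives
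$$\iint|R_s|\,dM\,dM\lessapprox N^{-1/2}. \tag{2.11}$$

**Step 2: Equal positions.** Let $s=s_0+r$ with $0\le r\le\delta$. Except with probability $\lessapprox\delta\langle v\rangle$, an inserted particle of velocity $v$ flies freely back to time $s_0$. Thus we may replace $R_s((x,v),(x,w))$ by $R_{s_0}((x-rv,v),(x-rw,w))$, with an averaged error $\lessapprox\delta$.

For $y=(x_y,w)$, let $\lambda_y$ be the law of $(x_y+r(w-v),v)$, where $r$ is uniform in $[0,\delta]$ and $v$ has law $M$. By (2.10) and Jensen's inequality,
$$\iint|R_{s_0}(z,y)|\,\lambda_y(dz)\,dM(y)\le\Big(\iiint|R_{s_0}(z_1,z_2)|\,\lambda_y(dz_1)\lambda_y(dz_2)\,dM(y)\Big)^{1/2}.$$
The relative position of $z_1$ and $z_2$ is $(r_1-r_2)w-r_1v_1+r_2v_2$. Since $w$ is Gaussian and $x_y$ is uniform, the pair has density at most $C|r_1-r_2|^{-3}$ with respect to $dM\,dM$, given $r_1,r_2$. The event $|r_1-r_2|\le\delta^2$ has probability at most $2\delta$. By (2.11), the right side is $\lessapprox(\delta+\delta^{-6}N^{-1/2})^{1/2}\lesssim\sqrt\delta$. Summing over windows of length $\delta$ proves the lemma. ∎

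We now come to the main estimate. Set
$$F=\exp\big(\mathrm i(\tilde X_s-\mathbb E\tilde X_s)/\sqrt N\big),\qquad \Phi(s)=\mathbb EF .$$
Its Lipschitz constant on $\mathcal G$ is $\lessapprox N^{-1/2}$. We denote by $F,F^z,F^{z_*},F^{zz_*}$ its values when the configuration at time $s$ is $\omega$, $\omega+z$, $\omega+z_*$, $\omega+z+z_*$. Define
$$\alpha^h(z)=\sqrt N\,\mathbb E\big[(F^z-\Phi)B^h(z,\omega)\big],\qquad J^h=\theta(z,\omega+z_*)\,\theta(z_*,\omega+z)\,B^h(z,\omega+z_*).$$
By (2.7),
$$\sqrt N\,|\operatorname{Cov}(F,\chi(z,\cdot))|\lessapprox Na^3. \tag{2.12}$$
In particular $\int|\alpha^1|\,dM\lessapprox1$.

We write $\approx$ for equality up to $O(N^{-\kappa})$ in $L^1(d\gamma\,ds)$. Speeds above $\log N$ contribute negligibly, so we discard them. Thus $d\gamma\lessapprox M(v_*)\,dv_*\,dn\,dM$, and polynomial velocity weights do not affect $\approx$.

**Lemma 2.8 (closure).** *We have*
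$$\sqrt N\,\mathbb E\big[(F^{zz_*}-\Phi)J^h\big]\approx\alpha^h(z)+f^h(s,z)\,\alpha^1(z_*).$$

*Proof.* Write $J=J^h$, $B=B^h(z,\omega)$ and $J_0=\theta(z,\omega)\theta(z_*,\omega)B$.

**Step 1: Time shift.** Let $\mathcal F$ be the event that $z$ and $z_*$ are admissible and fly freely during $[s-\delta,s)$. It holds whenever $J\neq0$ or $J_0\ne0$. For $0<r<\delta$, a superscript $r$ denotes the state at time $s-r$. The configuration $\omega^r$ has law $\mathbb P$.

The change of variables to $(z^r,z_*^r)$ turns $a^2\,d\gamma\,dr$ into $dM\,dM$. On $\mathcal F$, the particle $z_*^r$ is the next partner of $z^r$, so it is determined by $z^r$ and the full configuration. Applying (2.4) twice, we get for $\Psi\ge0$
$$\frac1\delta\int_0^\delta\!\!\int\mathbb E\big[\mathbf 1_{\mathcal F}\Psi(z^r,\omega^r+z^r+z_*^r)\big]d\gamma\,dr\le\frac{\varepsilon}{\delta N}\,\mathbb E\sum_{z\in\omega}\Psi(z,\omega). \tag{2.13}$$

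**Step 2: Replacement of $J$ by $J_0$.** View $F$ and $G=J-J_0$ as functions of $\omega^r$. If $G\ne0$, then $\mathcal F$ holds and the pair meets backward. By Theorem 2.3(iii), this event has measure $\lessapprox N^{-1/6}$.

On this event, a move of $\omega^r$ can change $G$ in only two ways. It may insert a particle overlapping $z^r$ or $z_*^r$. Otherwise it must infect one of these two particles in $\omega^r+z^r$, $\omega^r+z_*^r$ or $\omega^r+z^r+z_*^r$. So the measure of such moves is at most one plus a sum of four influences.

Averaged in $r$, the squares of these influences have integral $\lessapprox\delta^{-1}$, by (2.4), (2.13) and Theorem 2.3(ii). Then (2.8) and Cauchy–Schwarz give
$$\iint\sqrt N\,|\operatorname{Cov}(F,J-J_0)|\,d\gamma\,ds\lessapprox(N^{-1/6}/\delta)^{1/2}.$$

**Step 3: Replacement of $J_0$ by $B$.** Now take $G=J_0-B$ and make moves at time $s$. By Lemma 2.5, the event $G\neq0$ has measure $\lessapprox\delta$ for $\mathbb P\otimes d\gamma\,ds$.

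A move that changes $G$ either takes place within distance $a$ of $z$ or $z_*$, or infects $z$ in $\omega+z$, or infects $z_*$ in $\omega+z_*$. The moves of the first kind have bounded measure. The two influences have second moments $\lessapprox1$. Hence
$$\iint\sqrt N\,|\operatorname{Cov}(F,J_0-B)|\,d\gamma\,ds\lessapprox\sqrt\delta .$$

**Step 4: Additivity.** Outside a negligible set, $|F^z-F|$ and $|F^{z_*}-F|$ are $\lessapprox N^{-1/2}$ for admissible insertions. On $\mathcal F$ the same bound holds for $|F^{zz_*}-F|$. To see this, use the Lipschitz property at time $s-r$ and (2.13) with $\Psi=\mathbf 1_{\mathcal G^c}$.

We discard the following events:

- the pair meets backward;
- $\theta(z,\omega)\theta(z_*,\omega)=0$;
- a particle infected by $z$ over $\omega$ belongs to $\mathcal I$ in $\omega$ or in $\omega+z$, or the same happens for $z_*$.

Their total measure is $\lessapprox\sqrt\delta$. For the last one this follows from (2.4) and (2.9).

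On the complement, $J=B$. By Lemma 2.2(b), the four systems have the same irregular collisions before time $s$, all between uninfected particles. Once these are added back, $\tilde X_s$ is a sum of functionals of single trajectories. Therefore the effects of the two insertions on $\tilde X_s$ add, which means $F^{zz_*}F=F^zF^{z_*}$. Consequently
$$F^{zz_*}-F=(F^z-F)+(F^{z_*}-F)+O(N^{-1+o(1)}).$$
With $\Gamma=\sqrt N\chi(z_*,\omega)(F^{z_*}-F)$, we obtain
$$\sqrt N\,\mathbb E[(F^{zz_*}-F)J]\approx\sqrt N\,\mathbb E[(F^z-F)B]+\mathbb E[\Gamma B].$$

**Step 5: Synthesis.** Split $F^{zz_*}-\Phi=(F-\Phi)+(F^{zz_*}-F)$. By Steps 2–4, the left side of the lemma is $\approx\alpha^h(z)+\mathbb E[\Gamma B]$.

For fixed $z_*$ and $n$, the variable $\Gamma$ does not depend on $v$, and $|\Gamma|\lessapprox1$ outside a negligible set. Lemmas 2.7 and 2.6 give $\mathbb E[\Gamma B]\approx f^h\,\mathbb E\Gamma$. Finally $\mathbb E\Gamma\approx\alpha^1(z_*)$ by (2.12). ∎

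## 2.4 Kinetic Limit

We now prove Theorem 2.1. The factor $r$ can be absorbed into the test functions without affecting any bound, so we take $r=1$ until the last step.

**Step 1: Equation for $\Phi$.** We differentiate $\Phi$ using (2.4) and (2.5), and expand $e^{\mathrm i\Delta/\sqrt N}$ to second order. Using the symmetry between $z$ and $z_*$, we get
$$\Phi'=\mathrm i\,T_1-T_2+O(N^{-1/2+o(1)}),$$
where
$$T_1=\int(\alpha^{c_0}\dot\phi+\alpha^1\dot g)\,dM+\frac1\varepsilon\int\sqrt N\,\mathbb E\big[(F^{zz_*}-\Phi)(J^{c_0}[\phi]+J^1[g])\big]d\gamma,$$
$$T_2=\frac1{4\varepsilon}\int\mathbb E\big[J^1F^{zz_*}\Delta^2\big]d\gamma .$$
All errors in the next two steps are $O(N^{-\kappa})$ in $L^1(0,S)$.

**Step 2: Estimate of $T_1$.** By Lemma 2.8, the collision integral may be replaced by
$$\frac1\varepsilon\int\Big\{\big(\alpha^{c_0}(z)+f(z)\alpha^1(z_*)\big)[\phi]+\big(\alpha^1(z)+\alpha^1(z_*)\big)[g]\Big\}d\gamma .$$
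In the terms containing $\alpha^1(z_*)$, we shift the position in $f,\phi,g$ from $x$ to $x+an$. This costs $\lessapprox a$ by the gradient bounds of Section 2.1. Exchanging the two particles in those terms, $T_1$ becomes
$$\int\alpha^{c_0}\big(\dot\phi+\varepsilon^{-1}\mathcal K\phi\big)dM+\int\alpha^1\big(\dot g+\varepsilon^{-1}\mathcal Lg+\varepsilon^{-1}\mathcal R[f,\phi]\big)dM .$$
This vanishes by (2.1).

**Step 3: Estimate of $T_2$.** As in Step 4 of Lemma 2.8, we may replace $J^1F^{zz_*}\Delta^2$ by
$$F\big(B[\phi]+B_*[\phi]_*+[g]+[g]_*\big)^2,\qquad B=B^{c_0}(z,\omega),\quad B_*=B^{c_0}(z_*,\omega).$$
Lemmas 2.6 and 2.7 give
$$\mathbb E[FB]\approx f\Phi,\qquad \mathbb E[FB^2]\approx\tilde f\Phi,\qquad \mathbb E[FBB_*]\approx f\,\mathbb E[FB_*]\approx ff_*\Phi,$$
and the symmetric relations. Hence $T_2$ may be replaced by $\frac12Q\Phi$. Since $Q\ge0$,
$$\Phi(S)=\Phi(0)\exp\Big(-\frac12\int_0^SQ\,ds\Big)+O(N^{-\kappa}).$$

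**Step 4: Initial data.** Let $\psi=c_0\phi(0)+g(0)$ and $F_\rho=\exp(\mathrm i\rho(\tilde X_0-\mathbb E\tilde X_0)/\sqrt N)$ for $0\le\rho\le1$. By (2.4) and (2.12),
$$\partial_\rho\mathbb EF_\rho=\mathrm i\sqrt N\int\psi\,\mathbb E\big[\chi\,(F_\rho e^{\mathrm i\rho\psi/\sqrt N}-\mathbb EF_\rho)\big]dM=-\rho\|\psi\|^2\,\mathbb EF_\rho+O(N^{-1/2+o(1)}).$$
So $\Phi(0)=e^{-\|\psi\|^2/2}+O(N^{-\kappa})$.

**Step 5: Synthesis.** By Lemma 2.5 we may replace $\tilde X_S$ by $X$, which proves the bound on the characteristic function. By (2.7), the fourth moment of $(X-\mathbb EX)/\sqrt N$ is $\lessapprox1$, and $\Sigma\lessapprox1$ by (2.2). Taylor expansion of the real part in $r$ then gives
$$|N^{-1}\operatorname{Var}X-\Sigma|\lessapprox r^2+r^{-2}N^{-\kappa}.$$
Taking $r=N^{-\kappa/4}$ completes the proof. ∎

## 2.5 Hydrodynamic Limit

We return to the time $t=\varepsilon s$. For $\mathcal A\in\{\mathcal K,\mathcal L\}$, put
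$$|||h|||_{\mathcal A}^2=\sup_t\|h\|^2-\varepsilon^{-2}\int_0^T\langle h,\mathcal Ah\rangle\,dt .$$

**Lemma 2.9.** *Suppose that $h$ vanishes after $t_J$, has jumps $h_j$ at the times $t_j$, and otherwise satisfies*
$$\partial_th+\varepsilon^{-1}v\cdot\nabla_xh+\varepsilon^{-2}\mathcal Ah=H_1+H_2,\qquad \mathbf PH_1=0.$$
*Then*
$$|||h|||_{\mathcal A}^2\lesssim\sum_j\|h_j\|^2+\int_0^T\big(\varepsilon^2\|\nu^{-1/2}H_1\|^2+\|\nu^{-1/2}H_2\|^2\big)dt .$$

*Proof.* Multiply by $h$ and integrate. The source $H_1$ pairs only with $h-\mathbf Ph$, which is controlled by (1.3). For $H_2$ we also use $\|\nu^{1/2}\mathbf Ph\|\lesssim\|h\|$. Young's inequality and Gronwall's inequality, backward in time, give the bound. ∎

### Proof of Theorem 1.1

**Step 1: Expansion of $\phi$ and $f$.** Let $\varphi$ vanish after $t_J$ and solve $\partial_t\varphi+D\Delta\varphi=0$ with jumps $\varphi_j$. Write
$$\phi=\varepsilon\big(\varphi+\varepsilon\hat v\cdot\nabla\varphi+h_\phi\big).$$
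The remainder $h_\phi$ has jumps $O(\varepsilon)$ and source
$$-\big(\partial_t\varphi+v\cdot\nabla(\hat v\cdot\nabla\varphi)\big)-\varepsilon\hat v\cdot\nabla\partial_t\varphi .$$
The bracket has zero velocity average, by isotropy and the definition of $D$. Lemma 2.9 gives $|||h_\phi|||_{\mathcal K}\lesssim\varepsilon$. Reversing time and velocity, the same argument gives $\sup_t\|f-c\|\lesssim\varepsilon$.

**Step 2: The coupling term.** Since $\mathcal R[1,h]=\mathcal Lh-\mathcal Kh$,
$$\varepsilon^{-2}\mathcal R[f,\phi]=c\nabla\varphi\cdot(v+\mathcal L\hat v)+\mathcal R[f-c,\hat v\cdot\nabla\varphi]+\varepsilon^{-1}\mathcal R[f,h_\phi].$$
By (1.2), the last two terms tend to zero in $L^2(\nu^{-1}dM\,dt)$. For the middle one we use that $f-c$ is bounded and tends to zero in measure, while $|[\hat v]|^2$ is $\gamma$-integrable.

**Step 3: Expansion of $g$.** Let $w$ vanish after $t_J$ and solve
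$$\partial_tw+\eta\Delta w+\nabla\mathsf p+c\nabla\varphi=0,\qquad\nabla\cdot w=0, \tag{2.14}$$
with jumps $w_j$ and with $\mathsf p$ of mean zero. Write
$$g=w\cdot v+\varepsilon(\hat A:\nabla w+\mathsf p)+h_g .$$
The terms of order $\varepsilon^{-1}$ in the equation cancel because $\nabla\cdot w=0$. The terms of order one are
$$\partial_tw\cdot v+v\cdot\nabla(\hat A:\nabla w)+v\cdot\nabla\mathsf p+c\nabla\varphi\cdot(v+\mathcal L\hat v).$$
This expression is odd in $v$. Isotropy gives
$$\int A_{ij}\hat A_{kl}M\,dv=\eta\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big), \tag{2.15}$$
so its projection onto the null space of $\mathcal L$ vanishes by (2.14). The remaining sources and the jumps of $h_g$ tend to zero. Hence $|||h_g|||_{\mathcal L}\to0$.

**Step 4: The variance.** By Step 1, $\|\phi(0)\|\lesssim\varepsilon$ and $\varepsilon^{-2}\iint[\phi]^2d\gamma\,dt\lesssim\varepsilon^2$. So only $g$ contributes to the limit of $\Sigma$. By (1.2), Step 3 and (2.15),
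$$\Sigma\to\|w(0)\|^2+2\eta\int_0^T\|\nabla w\|^2dt. \tag{2.16}$$

Let $\mathfrak m(dr)=\sum_jw_j\,\delta_{t_j}(dr)-\Pi(\varphi\nabla c)\,dr$. Since $\Pi(c\nabla\varphi)=-\Pi(\varphi\nabla c)$,
$$w(t)=\int_{[t,T]}e^{\eta(r-t)\Delta}\mathfrak m(dr),\qquad \sum_j\big(u_{t_j}(w_j)+\xi_{t_j}(\varphi_j)\big)=\int u_r(\mathfrak m(dr)).$$
In each Fourier mode we apply the identity
$$e^{-\lambda|r-r'|}=e^{-\lambda(r+r')}+2\lambda\int_0^{\min(r,r')}e^{-\lambda(r+r'-2t)}dt .$$
It shows that the variance of this Gaussian variable is the right side of (2.16).

**Step 5: Synthesis.** Given the trajectories, the variables $\sigma_i-B_i$ are independent and centred. Therefore
$$\sum_j\big(u^N_{t_j}(w_j)+\xi^N_{t_j}(\varphi_j)\big)=\frac{X-\mathbb EX}{\sqrt N}+O(\varepsilon)\quad\text{in }L^2 .$$
Theorem 2.1 and Step 4 give convergence of the characteristic function and of the variance. Since the times and test functions are arbitrary, the theorem follows. ∎

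### Proof of Corollary 1.2

Write $c_0=\sum_l\mathsf c_le^{\mathrm il\cdot x}$. By Theorem 1.1,
$$\mathcal S(t,k)=\sum_l|\mathsf c_l|^2|\Pi_{k-l}\,l|^2\int_0^t\!\!\int_0^te^{-D|k|^2(r+r')-\eta|k-l|^2|r-r'|-D|l|^2(2t-r-r')}\,dr\,dr' .$$
After multiplication by $|k|^4$, the $l$-th term is at most $D^{-2}|\mathsf c_l|^2|l|^2$, which is summable. For fixed $l$, we have $\Pi_{k-l}-\Pi_k\to0$. We rescale $r,r'$ by $|k|^{-2}$ and use
$$\int_0^\infty\!\!\int_0^\infty e^{-D(r+r')-\eta|r-r'|}dr\,dr'=\frac1{D(D+\eta)} .$$
Dominated convergence and Parseval's identity give the result. ∎

# 3. The Insertion Problem

In this section we prove Theorem 2.3. By reversibility it suffices to consider the forward flow.

## 3.1 Screening

**Lemma 3.1.** *Let $Z=U+W$, where $U\neq\emptyset$ is fixed and $W$ consists of $j$ particles with given velocities. Fix a subset $Y$ of the labels of $Z$, and let $Z$ and $Y$ each evolve in isolation on $[0,\tau]$. Consider the positions of $W$ for which every particle is linked to $U$ by a chain of collisions from these two dynamics. They form a set of volume at most $(2\pi a^2\tau\,\mathcal E(Z)^2)^j/j!$.*

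*Proof.* Start with $U$ as one group and the other particles as singletons. Record, in order of time, the collisions that join two different groups, and merge those groups. There are $j$ records, at times $r_1\le\dots\le r_j$. Each group evolves autonomously in both dynamics until it is merged.

The initial relative positions $y_1,\dots,y_j$ of the recorded pairs are coordinates with unit Jacobian. Given $y_1,\dots,y_{e-1}$, the motion of each group is known up to translation. So $y_e$ lies in a tube whose volume element is at most $\pi a^2|v_i-v_{i'}|\,dr_e$, where $(i,i')$ is the $e$-th pair. By energy conservation in each group, the sum over the pair and over the two dynamics is at most $2\pi a^2\mathcal E(Z)^2dr_e$. We integrate in the order $e=j,\dots,1$. ∎

We call $\omega$ *screened* if every $U\subset\omega$ is contained in a set $O(U)\subset\omega$, with $|O(U)|\le L|U|$, that has the following property. For each $Y\subset\omega\setminus O(U)$, the isolated trajectories of $Y$ stay at distance greater than $a$, during $[0,\tau]$, from the isolated trajectories of $O(U)$ and from those of $O(U)\setminus U$.

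In particular, during $[0,\tau]$, the set $U$ infects only particles of $O(U)$ over $\omega\setminus U$.

**Lemma 3.2.** *If $c_*$ is small enough, $\omega$ is screened except with negligible probability.*

*Proof.* **Step 1: Construction.** Fix $U\ne\emptyset$. Join two particles if they collide during $[0,\tau]$ in $\omega$ or in $\omega\setminus U$, and call the connected components *blocks*. Any union of blocks evolves autonomously in both systems.

Let $O_0$ be the union of the blocks that intersect $U$. Suppose that the isolated dynamics of some $Y\subset\omega\setminus O_l$ touches a trajectory of $O_l$ or of $O_l\setminus U$. Keeping one component, we may assume that $Y$ is connected by its own collisions. Let $Z$ be the union of the blocks that intersect $Y$, and put $O_{l+1}=O_l+Z$. When this process stops, we have a set $O$ with the required separation property.

We call a pair $Y\subset Z$ a *polymer* if $Z$ is connected by the collisions of the isolated dynamics of $Z$ and $Y$. Thus $O$ is the union of a root $(O_0\setminus U,O_0)$ and a tree of disjoint polymers, each touching its parent. The trajectories of each polymer depend only on its own particles.

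**Step 2: Sum over trees.** Give polymers with $j$ particles the measure $\frac{(eN)^j}{j!}dM^{\otimes j}$, summed over $Y$, and call the total measure $\mathfrak n$. The translations of a polymer $Z'$ for which it touches a given polymer or root $Z$, without initial overlap, have volume at most $4\pi a^2\tau\,\mathcal E(Z)\mathcal E(Z')$.

We use Lemma 3.1 with $U$ a single particle, the bound $\mathcal E^l\le8^ll!\,e^{\mathcal E/8}$, and $Na^2\tau=c_*$. For small $c_*$ this gives
$$\int\mathbf 1_{Z'\text{ touches }Z}\,e^{\mathcal E(Z')/8}\,d\mathfrak n\le\mathcal E(Z)\sum_{j\ge1}(Cc_*)^j\le\frac{\mathcal E(Z)}8 .$$
The total weight $\mathcal W_l(Z)$ of trees of depth at most $l$ attached to $Z$ satisfies
$$\mathcal W_{l+1}(Z)\le\exp\int\mathbf 1_{Z'\text{ touches }Z}\,\mathcal W_l(Z')\,d\mathfrak n .$$
By induction, $\mathcal W_l(Z)\le e^{\mathcal E(Z)/8}$ for all $l$. Applying Lemma 3.1 to the root, the total weight of all structures built on $U$ is at most
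$$e^{\mathcal E(U)/4}\sum_{j\ge0}(Cc_*)^j\le2e^{\mathcal E(U)/4}.$$

**Step 3: Synthesis.** These weights include the factor $e^{|O\setminus U|}$, and the correlation functions are bounded by the Poisson ones. Hence the probability that $|O|>L|U|$ for some $U$ is at most
$$\sum_{j\ge1}\frac{2(CN)^j}{j!}\,e^{-(L-1)j},$$
which is negligible. ∎

*Proof of Theorem 2.3(i).* Let $\mathcal G$ consist of the configurations with the following properties at each time $k\tau$, $0\le k\le K$: the configuration is screened, all its subsets have well-defined flows, and all speeds are at most $\log N$. We require the same after velocity reversal. By invariance, $\mathbb P(\mathcal G^c)$ is negligible.

Write the two systems at time $k\tau$ as $\zeta+U$ and $\zeta+V$, where $\zeta$ is the uninfected part. By Lemma 2.2(a), the particles infected at time $(k+1)\tau$ lie in $O(U)\cup O(V)$. So $|U|+|V|$ grows by a factor at most $2L$ in each step.

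Taking $U$ to be one particle shows that a collision cluster within one step has at most $L$ particles. This bounds the number of partners by $KL\le m$. By energy conservation, it also bounds the speeds by $\sqrt L\log N=L$. ∎

## 3.2 Estimates of Influences

*Proof of Theorem 2.3(ii).* For a move $p$ of $\omega$, let $U_k(p)$ be the set of particles of $\omega$ infected by time $k\tau$. Set
$$d_{i,k}=\Lambda_\omega\{p:i\in U_k(p)\},\qquad E_k=\mathbb E\sum_id_{i,k}^2 .$$
Let $I_k$ be the $\mathbb P\otimes(N\,dM)^{\otimes2}$-measure of the triples $(\omega,z,y)$ such that $z$ and $y$ are each admissible, and either overlap or meet over $\omega$ by time $k\tau$. Then $I_0\le\frac43\pi N^2a^3\le N$.

**Step 1: Estimate of $E_k$.** We have
$$E_k=\mathbb E\iint|U_k(p)\cap U_k(p')|\,\Lambda_\omega(dp)\Lambda_\omega(dp'),$$
and $|U_k(p)|\le m$ outside a negligible set. The pairs with $p=p'$ have expected measure at most $N$. Two overlapping insertions are counted in $I_0$.

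Any other pair of moves makes $\omega$ one of the four corners of a square $\zeta,\ \zeta+z,\ \zeta+y,\ \zeta+z+y$. If $U_k(p)\cap U_k(p')\ne\emptyset$, then $z$ and $y$ meet over $\zeta$ by time $k\tau$, by Lemma 2.2(b). Applying (2.4) at each corner gives
$$E_k\le m(N+4I_k)+1. \tag{3.1}$$

**Step 2: A criterion for meeting.** Suppose that $z$ and $y$ first meet during $(k\tau,(k+1)\tau]$. Up to a negligible measure, all four corners lie in $\mathcal G$. By Lemma 2.2(b), at time $k\tau$ they have the form
$$\zeta+U_\mu+U'_{\mu'},\qquad\mu,\mu'\in\{0,1\}.$$
Here $U_0,U_1$ are the two versions of the set infected by $z$, and $U'_0,U'_1$ are those for $y$. We claim that in at least one corner, with the screening sets of that corner,
$$U'_{\mu'}\cap O(U_\mu)\ne\emptyset\quad\text{and}\quad U_\mu\cap O(U'_{\mu'})\ne\emptyset. \tag{3.2}$$

Suppose that the first intersection is empty. Then $O(U_\mu)$ and $O(U_\mu)\setminus U_\mu$ evolve autonomously during the next step, whether or not $U'_{\mu'}$ is present. The trace of $U_\mu$ over $\zeta$ lies on their trajectories. The trace of $U'_{\mu'}$ lies on trajectories of subsets of the complement of $O(U_\mu)$. So $U_\mu$ and $U'_{\mu'}$ do not meet over $\zeta$. The same holds if the second intersection is empty.

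If (3.2) fails in every corner, then no $U_\mu$ meets any $U'_{\mu'}$. By Lemma 2.2, the trace of $z$ during this step is contained in the traces of $U_0$ and $U_1$ over $\zeta$. The trace of $y$ is contained in those of $U_0'$ and $U_1'$. So $z$ and $y$ do not meet, which proves the claim.

**Step 3: Counting.** We view the square from the corner given by (3.2), using (2.4). We must bound the measure of the pairs $(p,p')$, with $|U_k(p)|,|U_k(p')|\le m$, for which there exist
$$i\in U_k(p)\cap O(U_k(p')),\qquad i'\in U_k(p')\cap O(U_k(p)).$$
By symmetry, at the cost of a factor two, we may assume $d_{i',k}\le d_{i,k}$.

Given $p$, there are at most $Lm$ choices of $i'$. For each of them, the moves $p'$ with $i'\in U_k(p')$ have measure
$$d_{i',k}\le\sum_{i\in U_k(p)}d_{i,k}.$$
The integral of the last sum over $p$ is $\sum_id_{i,k}^2$. Hence
$$I_{k+1}\le I_k+2LmE_k+1. \tag{3.3}$$

**Step 4: Synthesis.** By (3.1) and (3.3), $N+I_{k+1}\le CLm^2(N+I_k)$. Therefore
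$$I_K+E_K\le(CLm^2)^{K+1}N\lessapprox N .$$
Since $\iint q^+\,dM\,dM\le N^{-2}I_K$, both claims follow. ∎

## 3.3 Non-Return Estimate

*Proof of Theorem 2.3(iii).* By reversibility, we consider an outgoing pair $(z,y)$ in forward time. Its law is the image of $\gamma$ under the collision map. We write $x_z=x_y+an_0$, and denote the velocities by $v$ and $v_y$. Let $q(s)$ be the integral, for this law, of the probability that both are admissible and meet over $\omega$ within time $s$. We must show $q(S)\lessapprox N^{-1/6}$.

In the integrals below, speeds above $R=10\sqrt{\log N}$ contribute $O(N^{-1})$, and we discard them.

**Step 1: Free flight.** The two free trajectories can touch again only by winding around the torus. Then $v-v_y$ points within an angle $Ca$ of one of at most $C(1+RS)^3$ lattice vectors. These pairs have measure $\lessapprox a^2$.

**Step 2: The first collision.** Any other pair can meet only after one of its particles hits a particle of $\omega$. By symmetry, suppose that the first hit is by $z$, at time $r$. From now on $z$ and $y$ denote the states at that time. Write $\omega(r)=\zeta+z_*$, where $z_*=(x_z+an,v_*)$ is the particle hit, and let $z',z_*'$ be the outgoing states.

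Suppose that none of the four pairs
$$(y,z_*),\qquad(y,z'),\qquad(y,z_*'),\qquad(z',z_*') \tag{3.4}$$
meets over $\zeta$ in the remaining time. By Lemma 2.2, the trace of $y$ is then its trace over $\zeta$. The trace of $z$ is contained in the traces of $z_*$, $z'$ and $z_*'$ over $\zeta$. So $z$ and $y$ do not meet.

We now sum over all hits using (2.6), which dominates the law of $\zeta$ by $\mathbb P$. The marginal law of $z$ is $\nu\,dM\le CR\,dM$. Hence the last pair in (3.4) contributes at most $CR\varepsilon^{-1}\int_0^sq(s-r)\,dr$.

**Step 3: The other three pairs.** Let $\tilde z$ be $z_*$, $z'$ or $z_*'$, with velocity $w$. Let $w+b$ be the velocity of $z$, $z_*'$ or $z'$, respectively. The collision map preserves $M(v)M(v_*)\,dv\,dv_*$. So the measure of the parameters is
$$\lessapprox\mathbf 1_{|b|\le2R}\,M(w)\,dw\,db\,dn\,dn_0\,dr\,dM(y).$$
The relative position is $x_{\tilde z}-x_y=an_0+r(w-v_y)+\mathsf x$, where in the three cases
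$$\mathsf x=rb+an,\qquad \mathsf x=r(b\cdot n)n,\qquad \mathsf x=r\big(b-(b\cdot n)n\big)+an .$$

Under $\mathbf 1_{|b|\le2R}\,db\,dn$, the law of $\mathsf x$ is rotation invariant. In the second case $|\mathsf x|=r|b\cdot n|$. In the third, $|\mathsf x|^2=r^2|b-(b\cdot n)n|^2+a^2$. In polar coordinates we find that the density of $\mathsf x$ is, respectively,
$$\lessapprox\frac1{r^3},\qquad\lessapprox\frac1{r|\mathsf x|^2},\qquad\lessapprox\frac1{r^2|\mathsf x|}.$$

Let $\rho=N^{-1/6}$. The parameters with $r\le\rho$ or $|v-w|\le\rho$ have measure $\lessapprox\rho$. For the others, $|\mathsf x|\ge\rho^2$ in the last two cases, so all three densities are $\lessapprox\rho^{-5}$. Projection onto the torus costs a factor $C(1+RS)^3\lessapprox1$.

Thus $(y,\tilde z)$ has density $\lessapprox\rho^{-5}$ with respect to $dM\,dM$. By Theorem 2.3(ii), each of these three pairs contributes $\lessapprox\rho+\rho^{-5}N^{-1}\lesssim N^{-1/6}$.

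**Step 4: Synthesis.** For $0\le s\le S$ we have shown
$$q(s)\le N^{-1/6+o(1)}+CR\varepsilon^{-1}\int_0^sq(r)\,dr .$$
By (1.1), $RS/\varepsilon\lesssim(\log N)^{9/10}$. Gronwall's inequality gives $q(S)\lessapprox N^{-1/6}$. ∎
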